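# Zero-Truncated Tensor Completion for Semirandom Planted Cliques Corrupted by Monotone Deletions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm for planted clique in the semirandom model of Feige and Kilian. In this model an adversary chooses every edge outside the clique and may also delete any of the random edges that leave it. A deleted edge is a false zero, which cannot be told apart from a true non-edge. Following the zero-truncation idea of López, Dunlavy and Lehoucq, we regard zeros as unobserved and complete a tensor built from the edges that remain.

Our main result shows that, for every fixed edge probability $p<1$, a planted clique of size $k\ge C_p\sqrt{n\log n}$ is recovered in a list of $O(n/k)$ cliques. The best previous algorithm that tolerates deletions needs $k\ge n^{1/2+\varepsilon}$ and time $n^{O(1/\varepsilon)}$. This answers a question of Błasiok, Buhai, Kothari and Steurer, who asked whether cliques of size $\tilde O(\sqrt n)$ can be found efficiently against a monotone adversary.

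## 1. Introduction

A clique of size $k$ planted in a random graph on $n$ vertices can be found in polynomial time once $k$ is of order $\sqrt n$ [1]. The simplest methods depend on the exact distribution of the graph and fail under small changes to it. Feige and Kilian [7] proposed a model that excludes such methods. Only the edges leaving the clique are random. An adversary who sees them deletes as many as it likes and chooses the rest of the graph freely.

Each of these two powers can be handled separately. Deletions from an otherwise random instance are tolerated at $k\approx\sqrt n$ [8]. An arbitrary graph outside the clique, with no deletions, is tolerated at $k\approx\sqrt{n\log n}$ [2, 10]. Against both powers, polynomial time has been known only for $k\ge n^{1/2+\varepsilon}$ [4]. Błasiok, Buhai, Kothari and Steurer [2] asked whether $k=\tilde O(\sqrt n)$ is attainable in the full model, or whether deletions create a computational–statistical gap.

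In this paper we show that it is attainable. Our starting point is the treatment of corrupted count data by López, Dunlavy and Lehoucq [11]. They do not try to decide which zeros are false. They trust the non-zero entries, declare the others unobserved, and solve a tensor completion problem. We apply this principle to a tensor of entrywise products of rows of the adjacency matrix. The missing entries are filled in by linear programming, so that the fibers of the tensor are as weakly correlated as possible. No completion can cancel the correlations caused by the clique, and these correlations locate it.

We first fix the model and notation. Let $V=\{1,\dots,n\}$, let $S\subseteq V$ have size $k$, and write $S^c=V\setminus S$. Let $H=(H_{uw})_{u\in S,\,w\in S^c}$ have independent Bernoulli$(p)$ entries. For a graph $G$ on $V$, let $A$ be its $0/1$ adjacency matrix with the convention $A_{vv}=1$. We call $G$ *admissible* if

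$$A_{uv}=1\quad(u,v\in S)\qquad\text{and}\qquad A_{uw}\le H_{uw}\quad(u\in S,\ w\in S^c).$$

The algorithm receives $G$ and $k$, and does not see $H$. Increasing $p$ only gives the adversary more choices, so it suffices to treat rational $p\in[1/2,1)$. Put $q=1-p$ and $\lambda=p/q\ge1$.

Logarithms are natural and $z_+=\max\{z,0\}$. Throughout, $p$ is fixed and $n$ exceeds a threshold that depends only on $p$.

**Theorem 1.** *For each rational $p\in[1/2,1)$ there is a deterministic polynomial-time algorithm with the following property. Suppose that*

$$k\ge168\,\lambda^{96}\sqrt{n\log n},\tag{1.1}$$

*and let $\delta=128\,n\log n/(qk)^2$, so that $\delta\le1/50$. With probability at least $1-1/n$ over $H$, the following hold simultaneously for all admissible $G$.*

1. *The algorithm returns at most $(1+2\delta)\,n/k$ cliques of size $k$, and one of them is $S$.*
2. *At most $2\delta k$ vertices of $S$ belong to any other returned clique.*

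For $p=1/2$, the condition is $k\ge168\sqrt{n\log n}$. A list is unavoidable, since the adversary can present $\lfloor n/k\rfloor$ disjoint cliques and no other edges. Our list therefore has asymptotically optimal length when $k\gg\sqrt{n\log n}$. By the second conclusion, one uniformly random vertex of $S$ identifies $S$ with probability at least $1-2\delta$.

Lists of length $O(n/k)$ are information-theoretically impossible for $k=o(\sqrt n)$, even without deletions [15]. Thus (1.1) is within a factor $O(\sqrt{\log n})$ of the best possible condition.

### 1.1. Connections with Prior Work and Innovations

The table compares polynomial-time guarantees for $p=1/2$ when the graph on $S^c$ is adversarial. Constant factors are omitted.

| Reference | Clique size | Deletions allowed |
|---|---|---|
| Feige and Kilian [7] | $n$ | yes |
| Charikar, Steinhardt and Valiant [5] | $n^{2/3}\log^{1/3}n$ | no |
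| McKenzie, Mehta and Trevisan [13] | $n^{2/3}$ | yes |
| Buhai, Kothari and Steurer [4] | $n^{1/2+\varepsilon}$, in time $n^{O(1/\varepsilon)}$ | yes |
| Błasiok, Buhai, Kothari and Steurer [2] | $\sqrt n\log^2n$ | no |
| Guruswami and Wang [10] | $\sqrt{n\log n}$ | no |
| Theorem 1 | $\sqrt{n\log n}$ | yes |

The closest result in our model is [4], which was motivated by Feige's question [6] of whether the $\sqrt n$ threshold survives the semirandom adversary. That algorithm certifies that the random cut has no large unbalanced biclique. At $k=\sqrt n\,\mathrm{polylog}(n)$ it takes time $n^{O(\log n/\log\log n)}$, and low-degree lower bounds in [4] suggest that this is inherent to certification. There was also a precedent for deletions changing a threshold, since they do so in community detection [14].

The closest method is that of [2], sharpened in [10] and extended to planted bipartite subgraphs in [12]. It multiplies signed rows of the adjacency matrix entrywise and relies on an isometry property of the products, which it never certifies. Deletions corrupt these products, so that the algorithm can no longer compute them.

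Our contribution is to use the uncorrupted products only as *feasible points* of a completion problem. Their existence bounds the cost of the completion that we compute, and a sum-of-squares identity shows that the clique's signal survives. No biclique certificate is produced, so the lower bounds of [4] do not apply.

Several ingredients come from earlier work. The treatment of zeros is from [11], although we replace low rank and likelihood by a correlation penalty. Products of rows are from [2]. Property (R2) below is proved by the $1$-norm argument of [10], which follows Wootters [17]. The final semidefinite program and its exchange argument are adapted from [13], and the clean-up and pruning steps from [4].

## 2. The Algorithm

The algorithm uses the parameters

$$d=48,\qquad\Lambda=\lambda^d,\qquad h=\min\{j\in\mathbb N:8\Lambda p^j\le1\},\qquad t=h+2d,\qquad r=128\,q^{-2}\log n.$$

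All but $r$ are constants. For $J\subseteq V$, let $N(J)=\{w\in V:A_{uw}=1\text{ for all }u\in J\}$. Define the penalty

$$\psi(z)=(z-k/2)_+.$$

### 2.1. Zero-Truncated Completion

Let $U\subseteq V$. A *tuple* is a sequence $a=(a_1,\dots,a_t)$ of distinct vertices of $U$. Its *core* is $I_a=\{a_1,\dots,a_d\}$, and its *mask* is $J_a=\{a_{d+1},\dots,a_t\}$. Define the box

$$K_a=\Big\{x\in[-\Lambda,\Lambda]^V:\ x(w)=1\text{ for }w\in N(I_a\cup J_a),\quad x(w)=0\text{ for }w\notin N(J_a)\Big\}.$$

The mask selects the coordinates in use. Among these, a coordinate is observed if all its edges to the core are present. If any of those edges is absent, the coordinate is unobserved and is left free.

Process the tuples in lexicographic order $\prec$. For each $a$, choose $x_a\in K_a$ such that

$$\sum_{b\prec a}\psi(\langle x_a,x_b\rangle)\le1+\min_{x\in K_a}\sum_{b\prec a}\psi(\langle x,x_b\rangle).\tag{2.1}$$

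This is a linear program. The vectors $x_a$ are the fibers of the completed tensor. Note that their coordinates range over all of $V$, whatever $U$ is.

Define $F_a:U^t\to[0,\infty)$ by $F_a(b)=\psi(\langle x_a,x_b\rangle)$ when $b$ is a tuple with $b\prec a$, and by $F_a(b)=0$ otherwise.

### 2.2. Refinement

Let $F:U^t\to[0,\infty)$. For $\pi\in U^j$ with $0\le j\le t$, write $F(\pi)$ for the sum of $F$ over all sequences that begin with $\pi$. For each $\pi$ of length less than $t$, list the vertices $v\in U$ in decreasing order of $F(\pi,v)$, breaking ties by label. The nonempty initial segments of these lists are the *leading sets* of $F$.

The *children* of $U$ are the leading sets of all the functions $F_a$ computed from $U$. Let $\mathcal U$ consist of $V$ and its descendants through generation $2t$.

### 2.3. Recovery and Pruning

For each $U\in\mathcal U$, find a feasible matrix $X$ whose value is within $1$ of the optimum of

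$$\max\sum_{u,v\in U}X_{uv}\quad\text{subject to}\quad X\succeq0,\quad X_{vv}=1,\quad X_{uv}=0\text{ if }A_{uv}=0.\tag{2.2}$$

For each $v\in U$, form the sets

$$\begin{aligned}
Y_v&=\{w\in U:X_{vw}\ge1/2\},\\
Z_v&=\Big\{w\in V:\sum_{u\in Y_v}A_{uw}\ge(1-q/4)|Y_v|\Big\},\\
C_v&=\Big\{w\in V:\sum_{u\in Z_v}A_{uw}\ge k\Big\}.
\end{aligned}$$

Collect the distinct $k$-cliques among the sets $C_v$, over all $U$ and $v$. Return those that meet every other collected clique in at most $r$ vertices.

Appendix B verifies that the running time is polynomial.

## 3. Main Theorems and Proofs

Theorem 1 follows from two deterministic results. The first says that completion and refinement find a set in which the clique is relatively large. The second says that such a set suffices for recovery. Proofs of the supporting lemmas are in Appendix A.

For $u\in S$, $w\in S^c$ and $I\subseteq S$ with $|I|=d$, put

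$$\xi_{uw}=\frac{H_{uw}-p}{q}\in\{1,-\lambda\},\qquad\chi_I(w)=\prod_{u\in I}\xi_{uw}\in[-\Lambda,\Lambda].$$

In an admissible graph, the non-zero entries of the cut can be trusted:

$$A_{uw}=1\ \Longrightarrow\ \xi_{uw}=1\qquad(u\in S,\ w\in S^c).\tag{3.1}$$

We call $H$ *regular* if it has the following three properties.

**(R1)** In $H$, each vertex of $S^c$ has at most $(1-q/2)k$ neighbors. Any $h$ distinct vertices of $S^c$ have at most $2p^hk$ common neighbors.

**(R2)** For every $y\in[-\Lambda,\Lambda]^{S^c}$,
$$\sum_{I\subseteq S,\ |I|=d}\big(\langle\chi_I,y\rangle-k/4\big)_+\le n^2.$$

**(R3)** For all nonempty $S'\subseteq S$ and $W\subseteq S^c$, the submatrix $\xi_{S'\times W}$ has operator norm at most $4q^{-1}\sqrt{(|S'|+|W|)\log n}$.

**Theorem 2.** *Assume (1.1). If $H$ is regular and $G$ is admissible, then some $U\in\mathcal U$ satisfies*

$$|U\cap S|\ge n^{1/3}\qquad\text{and}\qquad|U|\le n^{1/8}|U\cap S|.\tag{3.2}$$

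**Theorem 3.** *Under the same assumptions, if some $U\in\mathcal U$ satisfies (3.2), then the returned list satisfies both conclusions of Theorem 1.*

Randomness enters only through the next lemma.

**Lemma 4.** *Under (1.1), $H$ is regular with probability at least $1-1/n$.*

*Proof of Theorem 1.* Since $1/q=1+\lambda\le2\lambda$, condition (1.1) gives $\delta\le512/168^2<1/50$. Regularity is a property of $H$ alone. On the event of Lemma 4, Theorems 2 and 3 therefore apply to every admissible $G$. ∎

### 3.1. Zero-Truncated Completion and Refinement: Proof

We measure the progress made by a nonempty set $U$ with the quantity

$$Q(U)=\frac{|U\cap S|^4}{|U|}.$$

The proof compares two bounds on the penalties $F_a$ of the tuples inside $S$. Their total is small, because the uncorrupted products are feasible in (2.1). The part carried by other tuples inside $S$ is large, because all these fibers equal $1$ on $S$. The following lemma turns this imbalance into a child with larger $Q$.

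**Lemma 5.** *Let $F:U^t\to[0,\infty)$ and $B>0$. If every leading set $U'$ of $F$ has $Q(U')\le B$, then*

$$\sum_{b\in(U\cap S)^t}F(b)^{1/4}\le B^{t/4}(1+\log n)^t\Big(\sum_{b\in U^t}F(b)\Big)^{1/4}.$$

*Proof of Theorem 2.* Fix $U\subseteq V$, and write $m=|U|$ and $s=|U\cap S|$. Suppose that

$$s\ge n^{1/3}\qquad\text{and}\qquad m>n^{1/8}s.\tag{3.3}$$

Steps 1–3 show that $U$ has a child $U'$ with $Q(U')>n^{1/t}Q(U)$.

Let $\mathcal P$ be the set of tuples all of whose entries lie in $U\cap S$, and let $M=|\mathcal P|$. For large $n$ we have $s^t/2\le M\le s^t$.

**Step 1: the total penalty is small.** For $a\in\mathcal P$ define

$$x_a^*(w)=\begin{cases}1,&w\in S,\\ \chi_{I_a}(w)\,\mathbf 1\{w\in N(J_a)\},&w\in S^c.\end{cases}$$

This vector lies in $[-\Lambda,\Lambda]^V$. It vanishes outside $N(J_a)$, because $S\subseteq N(J_a)$. By (3.1), it equals $1$ on $N(I_a\cup J_a)$. Hence $x_a^*\in K_a$, regardless of which edges were deleted. Since $\psi\ge0$, inequality (2.1) gives

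$$\sum_{a\in\mathcal P}\sum_bF_a(b)\le M+\sum_b\sum_{a\in\mathcal P}\psi(\langle x_a^*,x_b\rangle),\tag{3.4}$$

where $b$ now ranges over all tuples.

Call $b$ *heavy* if at least $d$ of its entries lie in $S$. There are at most $2^ts^dm^{t-d}$ heavy tuples, and each satisfies $\sum_{w\in S}x_b(w)\le\Lambda k$.

If $b$ is not heavy, then its mask, which has $h+d$ vertices, contains at least $h$ vertices of $S^c$. The vector $x_b$ is supported on $N(J_b)$, so (R1) and the choice of $h$ give

$$\sum_{w\in S}x_b(w)\le\Lambda\,|N(J_b)\cap S|\le2\Lambda p^hk\le k/4.$$

For a mask $J$, let $y_{J,b}\in[-\Lambda,\Lambda]^{S^c}$ be the restriction of $x_b\mathbf 1_{N(J)}$ to $S^c$. Then

$$\langle x_a^*,x_b\rangle=\sum_{w\in S}x_b(w)+\langle\chi_{I_a},y_{J_a,b}\rangle.$$

Using $(z+z')_+\le z_++z'_+$, we obtain

$$\psi(\langle x_a^*,x_b\rangle)\le\Lambda k\,\mathbf 1\{b\text{ is heavy}\}+\big(\langle\chi_{I_a},y_{J_a,b}\rangle-k/4\big)_+.$$

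Fix $b$ and the last $t-d$ entries of $a$. The vector $y_{J_a,b}$ is then fixed. By (R2), the sum of the last term over the first $d$ entries of $a$ is at most $d!\,n^2$. Property (R2) holds for all $y$ at once, so the dependence of $x_b$ on $H$ and on the adversary is harmless.

Substituting into (3.4), and using (3.3) and $d=48$, we find

$$\sum_{a\in\mathcal P}\sum_bF_a(b)\le s^tm^t\Big(m^{-t}+2^t\Lambda k\,(s/m)^d+d!\,n^2s^{-d}\Big)\le c\,s^tm^tn^{-5},\tag{3.5}$$

where $c=1+2^t\Lambda+d!$.

**Step 2: the signal cannot be cancelled.** If $a\in\mathcal P$, then $S\subseteq N(I_a\cup J_a)$, so $x_a=1$ on $S$. Whatever values were chosen on $S^c$,

$$\Big\|\sum_{a\in\mathcal P}x_a\Big\|_2^2\ge kM^2.$$

Expand the square and use $\|x_a\|_2^2\le\Lambda^2n$ and $\psi(z)\ge z-k/2$. For large $n$ this gives

$$\sum_{a,b\in\mathcal P}F_a(b)\ge\frac{kM^2-M\Lambda^2n}{2}-\frac k2\cdot\frac{M^2}{2}\ge\frac{kM^2}{8}\ge s^{2t}.\tag{3.6}$$

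**Step 3: some child makes progress.** Let $B=n^{1/t}s^4/m$, and suppose that every child $U'$ has $Q(U')\le B$. Then Lemma 5 applies to each $F_a$.

Since $F_a(b)\le\Lambda^2n$, we have $F_a(b)\le(\Lambda^2n)^{3/4}F_a(b)^{1/4}$. Combining (3.6), Lemma 5, Hölder's inequality and (3.5) yields

$$\begin{aligned}
s^{2t}&\le(\Lambda^2n)^{3/4}B^{t/4}(1+\log n)^t\sum_{a\in\mathcal P}\Big(\sum_bF_a(b)\Big)^{1/4}\\
&\le(\Lambda^2n)^{3/4}B^{t/4}(1+\log n)^t\,s^{3t/4}\big(c\,s^tm^tn^{-5}\big)^{1/4}.
\end{aligned}$$

Take fourth powers and use $B^tm^t=ns^{4t}$. The powers of $s$ cancel, leaving

$$1\le\frac{c\,\Lambda^6(1+\log n)^{4t}}{n}.$$

This is false for large $n$. Hence some child has $Q(U')>n^{1/t}Q(U)$.

**Step 4: iteration.** Start from $U_0=V$, for which $Q(U_0)=k^4/n\ge n$. Every nonempty set satisfies $Q(U)\le|U\cap S|^3\le n^3$. In particular, $Q(U_i)\ge n$ implies $|U_i\cap S|\ge n^{1/3}$.

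Thus either $U_i$ satisfies (3.2), or it satisfies (3.3) and has a child $U_{i+1}$ with $Q(U_{i+1})>n^{1/t}Q(U_i)$. If the second case occurred $2t$ times in succession, we would have $Q(U_{2t})>n^3$, which is impossible. Therefore some $U_i$ with $i<2t$ satisfies (3.2). ∎

### 3.2. Recovery and Pruning: Proof

We need one consequence of (R3), which says that the cut has no large dense block.

**Lemma 6.** *Let $H$ be regular and $G$ admissible. Let $S'\subseteq S$ and $W\subseteq S^c$. If every vertex of $W$ has at least $(1-q/2)|S'|$ neighbors in $S'$ in the graph $G$, then $\min\{|S'|,|W|\}\le r$.*

*Proof of Theorem 3.* Let $U$ satisfy (3.2). Put $S'=U\cap S$, $W=U\setminus S$, $s=|S'|$ and $m=|U|$.

**Step 1: the semidefinite program isolates $S'$.** Let $P$ be any feasible matrix for (2.2), and write $P_{uv}=\langle z_u,z_v\rangle$ with unit vectors $z_u$. By (3.1), $P_{uw}=\xi_{uw}P_{uw}$ on $S'\times W$. Property (R3) therefore gives

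$$\sum_{u\in S',\,w\in W}P_{uw}=\sum_{u\in S',\,w\in W}\xi_{uw}\langle z_u,z_w\rangle\le\|\xi_{S'\times W}\|\sqrt{s|W|}\le\Delta,\tag{3.7}$$

where $\Delta=4q^{-1}m\sqrt{s\log n}$. The bound is trivial if $W$ is empty. By (3.2),

$$\Delta/s^2\le4q^{-1}n^{1/8-1/6}\sqrt{\log n}=o(1).$$

Let $X$ be the computed solution. Replace its $S'\times S'$ block by ones and its two off-diagonal blocks by zeros. The resulting matrix is feasible, so near-optimality of $X$ and (3.7) imply

$$\sum_{u,v\in S'}(1-X_{uv})\le1+2\sum_{u\in S',\,w\in W}X_{uw}\le1+2\Delta.$$

The entrywise square of $X$ is also feasible, by the Schur product theorem. Hence (3.7) gives $\sum_{u\in S',w\in W}X_{uw}^2\le\Delta$. By averaging, some $v\in S'$ satisfies

$$\sum_{u\in S'}(1-X_{vu})+\sum_{w\in W}X_{vw}^2\le\frac{1+3\Delta}{s}=o(s).$$

Every term on the left is nonnegative. Each vertex in the symmetric difference of $Y_v$ and $S'$ contributes at least $1/4$. These two sets therefore differ in $o(s)$ vertices. For large $n$,

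$$|Y_v\setminus S|\le(q/4)|Y_v|\qquad\text{and}\qquad|Y_v\cap S|>r.$$

**Step 2: exact recovery.** Each $w\in S$ has $A_{uw}=1$ for all $u\in Y_v\cap S$, so $S\subseteq Z_v$. For each $w\in Z_v\setminus S$, the number of its neighbors in $Y_v\cap S$ is at least

$$(1-q/4)|Y_v|-|Y_v\setminus S|\ge(1-q/2)|Y_v\cap S|.$$

Lemma 6 then gives $|Z_v\setminus S|\le r$.

Since $S\subseteq Z_v$, we have $S\subseteq C_v$. By (R1), a vertex of $S^c$ has at most $(1-q/2)k+r<k$ neighbors in $Z_v$, counting itself. Thus $C_v=S$, and $S$ is collected.

**Step 3: pruning.** Let $C\ne S$ be any $k$-clique of $G$. The set $C\setminus S$ is nonempty, and each of its vertices is adjacent to all of $C\cap S$. By (R1), $|C\cap S|\le(1-q/2)k$, so $|C\setminus S|\ge qk/2>r$. Lemma 6 now gives $|C\cap S|\le r$. Therefore $S$ is returned.

Suppose $L$ cliques are returned, and let $e_v$ be the number of them that contain $v$. Their pairwise intersections have size at most $r$. By the Cauchy–Schwarz inequality,

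$$\frac{(Lk)^2}{n}\le\sum_{v\in V}e_v^2\le Lk+L^2r.$$

Since $\delta=rn/k^2$, this rearranges to

$$L\le\frac{n}{(1-\delta)k}\le(1+2\delta)\frac nk.$$

Finally, the other returned cliques cover at most $Lr\le(1+2\delta)\delta k\le2\delta k$ vertices of $S$. ∎

## 4. Conclusions

We have shown that planted cliques of size $C_p\sqrt{n\log n}$ can be list-decoded in polynomial time in the full Feige–Kilian model, for every fixed $p<1$. Monotone deletions therefore open no polynomial gap between the computational and statistical thresholds. As in [11], the method never classifies a zero as true or false. It needs only that the uncorrupted data be one feasible completion of the non-zero entries.

The result has limitations. The exponent of the running time is very large and grows as $p\to1$, so the algorithm is not practical and we report no experiments. Theorem 1 also does not reach $k=O(\sqrt n)$, the strongest form of Feige's question. Natural next problems are a fast algorithm that tolerates deletions, and a treatment of the case in which $1-p$ tends to zero with $n$.

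## Appendix A. Proofs of Lemmas

### A.1. Required Tools

We use four standard facts. For (a)–(c) see [3, Chapters 2, 6 and 11], and for (d) see [16, Chapter 4]. Below, $\eta_1,\dots,\eta_\ell$ are independent random elements. The $\epsilon_i$ are independent uniform signs, independent of everything else.

**(a) Symmetrization.** For a finite class $\mathcal F$ of bounded functions,
$$\mathbb E\max_{f\in\mathcal F}\sum_i\big(f(\eta_i)-\mathbb Ef(\eta_i)\big)\le2\,\mathbb E\max_{f\in\mathcal F}\sum_i\epsilon_if(\eta_i).$$

**(b) Contraction and the maximal inequality.** For a finite nonempty set $T\subset\mathbb R^\ell$,
$$\mathbb E\max_{z\in T}\sum_i\epsilon_i|z_i|\le\mathbb E\max_{z\in T}\sum_i\epsilon_iz_i\le\max_{z\in T}\|z\|_2\sqrt{2\log|T|}.$$

**(c) Bounded differences.** Suppose that changing $\eta_i$ changes $D=D(\eta_1,\dots,\eta_\ell)$ by at most $c_i$. Then, for $z>0$,
$$\mathbb P(D\ge\mathbb ED+z)\le\exp\Big(-2z^2\Big/\sum_ic_i^2\Big).$$

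**(d) Nets.** The unit sphere of $\mathbb R^j$ has a $1/4$-net with at most $9^j$ points. The operator norm of a matrix $R$ is at most $2\max x^{\mathsf T}Ry$, where $x$ and $y$ range over such nets.

### A.2. Proof of Lemma 4

We show that each property fails with probability at most $n^{-2}$.

**Property (R1).** The two counts are binomial, with $k$ trials and success probabilities $p$ and $p^h$. By (c) and a union bound, the failure probability is at most

$$ne^{-q^2k/2}+n^he^{-2p^{2h}k}.$$

Since $k\ge\sqrt n$, this is at most $n^{-2}$ for large $n$.

**Property (R2).** We follow the argument of [10, 17]. For a nonempty family $\mathcal T$ of $d$-subsets of $S$, put

$$f_{\mathcal T}(w)=\frac1{|\mathcal T|}\sum_{I\in\mathcal T}\chi_I(w)\in[-\Lambda,\Lambda].$$

This depends only on column $w$ of $H$. The variables $\xi_{uw}$ are independent, with mean $0$ and variance $\lambda$. Hence $\mathbb E\chi_I(w)\chi_{I'}(w)=\Lambda\mathbf 1\{I=I'\}$, and so $\mathbb E|f_{\mathcal T}(w)|\le\sqrt{\Lambda/|\mathcal T|}$. Define

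$$D=\max_{\mathcal T}\sum_{w\in S^c}\big(|f_{\mathcal T}(w)|-\mathbb E|f_{\mathcal T}(w)|\big).$$

Apply (a), and then apply (b) conditionally on $H$. Each $f_{\mathcal T}$ is an average of vectors $\chi_I$, of which there are at most $n^d$. Therefore

$$\mathbb ED\le2\,\mathbb E\max_{\mathcal T}\sum_w\epsilon_wf_{\mathcal T}(w)=2\,\mathbb E\max_I\sum_w\epsilon_w\chi_I(w)\le2\Lambda\sqrt{2dn\log n}.$$

Changing one column changes $D$ by at most $\Lambda$. By (c), with probability at least $1-n^{-2}$,

$$D\le(2\sqrt{96}+1)\Lambda\sqrt{n\log n}\le21\Lambda\sqrt{n\log n}\le\frac{k}{8\Lambda}.$$

The last inequality is (1.1), since $\Lambda^2=\lambda^{96}$.

On this event, take any $y\in[-\Lambda,\Lambda]^{S^c}$ and let $\mathcal T=\{I:\langle\chi_I,y\rangle>k/4\}$. If $\mathcal T$ is empty, the sum in (R2) is zero. Otherwise it equals

$$\begin{aligned}
|\mathcal T|\Big(\langle f_{\mathcal T},y\rangle-\frac k4\Big)
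&\le|\mathcal T|\Big(\Lambda n\sqrt{\Lambda/|\mathcal T|}+\Lambda D-\frac k4\Big)\\
&\le\Lambda^{3/2}n\sqrt{|\mathcal T|}-\frac{k|\mathcal T|}{8}\ \le\ \frac{2\Lambda^3n^2}{k}.
\end{aligned}$$

This is at most $n^2$ for large $n$.

**Property (R3).** Fix $S'$ and $W$, and put $j=|S'|+|W|$. Each $\xi_{uw}$ is centered and lies in an interval of length $1/q$. For fixed unit vectors $x$ and $y$, fact (c) gives

$$\mathbb P\Big(x^{\mathsf T}\xi_{S'\times W}\,y\ge2q^{-1}\sqrt{j\log n}\Big)\le n^{-8j}.$$

The pair $(S',W)$ is determined by its union, so there are at most $n^j$ pairs of total size $j$. By (d) and a union bound, (R3) fails with probability at most $\sum_{j\ge2}(9n^{-7})^j\le n^{-2}$. ∎

### A.3. Proof of Lemma 5

Fix a prefix $\pi$ of length less than $t$, and list $U$ in decreasing order of $F(\pi,v)$ as in Section 2.2. Suppose that the $i$-th vertex of $S$ in this list is $v$, and that it occupies position $j$.

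The first $j$ vertices form a leading set, so $i^4\le Bj$. The values $F(\pi,\cdot)$ are nonnegative and sum to $F(\pi)$. Hence

$$F(\pi,v)\le\frac{F(\pi)}{j}\le\frac{B\,F(\pi)}{i^4}.$$

Taking fourth roots and summing over $i\le n$ gives

$$\sum_{v\in U\cap S}F(\pi,v)^{1/4}\le B^{1/4}(1+\log n)\,F(\pi)^{1/4}.$$

Applying this inequality to coordinates $t,t-1,\dots,1$ in turn proves the lemma. ∎

### A.4. Proof of Lemma 6

We may assume that both sets are nonempty. Since $H\ge A$ on the cut, each $w\in W$ satisfies

$$\sum_{u\in S'}\xi_{uw}\ge\frac{(1-q/2)-p}{q}\,|S'|=\frac{|S'|}{2}.$$

Sum over $w$, and apply (R3) to the all-ones vectors:

$$\frac{|S'||W|}{2}\le4q^{-1}\sqrt{(|S'|+|W|)\log n}\,\sqrt{|S'||W|}.$$

Thus $|S'||W|\le64q^{-2}(|S'|+|W|)\log n\le r\max\{|S'|,|W|\}$, which proves the claim. ∎

## Appendix B. Implementation Details

**Completion.** Introduce one variable for each term $\psi(\langle x,x_b\rangle)$. The minimization in (2.1) becomes a linear program with $O(n^t)$ variables and constraints.

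To keep bit lengths from growing along the sequence of programs, round each free coordinate of an optimal solution toward zero, to a multiple of $1/(\lceil\Lambda\rceil n^{t+1})$. The rounded vector stays in $K_a$. Each inner product changes by at most $n^{-t}$, so the objective changes by at most $1$, as (2.1) permits. All coefficients then have $O(\log n)$ bits.

**Semidefinite programs.** Use the entries of $X$ indexed by edges of $G[U]$ as coordinates. The feasible region of (2.2) lies in the cube of radius $1$ about the identity. By diagonal dominance, it contains the cube of radius $1/n$ about the identity. The ellipsoid method [9] therefore finds, in polynomial time, a rational feasible point whose value is within $1$ of the optimum.

**Total cost.** A set has at most $tn^{2t}$ children, and there are $2t$ generations. The running time is therefore $n^{O(t^2)}$, where $t=O(q^{-1}\log(1/q))$ does not depend on $n$ or $k$.
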